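\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\def\R{{\mathbb R}}\def\p{\partial}\def\ep{\epsilon}\def\lam{\lambda}
\def\ka{\kappa}\def\ni{\noindent}

\title{Airy Functions and the Loss of Derivatives for Waves\\
on the Engel Group and for Grushin Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that the Euclidean $L^p$ estimates of Miyachi and Peral for the wave
equation do not extend to all sub-Laplacians. On the Engel group, and on the
model filiform group of every step at least three, the loss of derivatives is
at least $(d-\frac23)|\frac1p-\frac12|$ instead of $(d-1)|\frac1p-\frac12|$,
where $d$ is the topological dimension. For the Grushin operators
$-\p_x^2-x^{2m}\Delta_y$, $m\geq2$, we prove that this larger number is the
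exact loss. Both results are obtained by partial Fourier transform.
\end{abstract}

\section{Introduction}

Let $L=-\sum X_j^2$ be a sub-Laplacian on $\R^d$ and set, for $1\leq p\leq\infty$,
\begin{equation}
s_p(L)=\inf\{s\geq0:\ (1+L)^{-s/2}\cos\sqrt L\ \text{ is bounded on }L^p\}.
\end{equation}
This is the number of derivatives lost in $L^p$, at time one, by the solution
of $u_{tt}+Lu=0$, $u(0)=f$, $u_t(0)=0$. We want to decide whether it is always
given by the Euclidean formula
\begin{equation}\label{mp}
s_p(L)=(d-1)\Big|\frac1p-\frac12\Big| .
\end{equation}

For the Laplacian, (\ref{mp}) is due to Miyachi \cite{mi} and Peral \cite{pe}.
Seeger, Sogge and Stein \cite{sss} extended it to elliptic operators on compact
manifolds. The same estimates, with $d$ the topological and not the homogeneous
dimension, were then found on Heisenberg groups by M\"uller and Stein
\cite{mst}, on groups of Heisenberg type by M\"uller and Seeger \cite{mse}, and
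on M\'etivier groups by Martini and M\"uller \cite{mm}. Meyer \cite{me} obtained
them for $-\p_x^2-x^2\p_y^2$ with data in a strip.

In the other direction, Martini, M\"uller and Nicolussi Golo \cite{mmn} proved
that no sub-Laplacian, of any step, loses fewer derivatives than (\ref{mp})
predicts. Their theorem leaves open whether equality always holds. To our
knowledge, no sub-Laplacian with a larger loss was known.

We study two families of operators on $\R\times\R^n$, so that $d=n+1$:
\begin{eqnarray}
G_m&=&-\p_x^2-x^{2m}\Delta_y,\qquad n\geq1,\\
F_m&=&-\p_x^2-(\p_{y_0}+x\p_{y_1}+\dots+x^m\p_{y_m})^2,\qquad n=m+1 .
\end{eqnarray}
The first consists of Grushin operators. The operator $F_m$ is the
left-invariant sub-Laplacian of the model filiform Carnot group of step $m+1$.
This is the Heisenberg group if $m=1$ and the Engel group if $m=2$.
For every $m\geq2$ and $1\leq p\leq\infty$ we prove that
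$$
s_p(F_m)\geq\Big(d-\frac23\Big)\Big|\frac1p-\frac12\Big|
\qquad\text{and}\qquad
s_p(G_m)=\Big(d-\frac23\Big)\Big|\frac1p-\frac12\Big| .
$$
Hence (\ref{mp}) fails for every $p\neq2$. On the Engel group $s_1\geq5/3$
rather than $3/2$. For $-\p_x^2-x^4\p_y^2$ in the plane $s_1=2/3$ rather than
$1/2$. The excess for $G_m$ depends neither on $m$ nor on $n$.

Our method is the one by which Barros-Neto and Cardoso \cite{bc} computed
fundamental solutions of the generalized Tricomi operator, here written
$\p_x^2+x\Delta_y$. One takes the Fourier transform in $y$, solves the
resulting ordinary differential equation by Airy functions, and transforms back,
using spherical coordinates and Bessel functions in the radial case. For our
operators the Airy functions give asymptotic rather than exact solutions, and
the excess comes from the second term of the Bohr--Sommerfeld rule. That term
vanishes for the harmonic oscillator, which governs the case $m=1$. For
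$m\geq2$ it destroys the homogeneity of the phase and thickens the sheets of
the wave front. At frequency $\lam$, the modes of order $\lam^{1/3}$ produce
sheets as thick as the gaps between them.

The paper is arranged as follows. Section \ref{pr} writes the wave kernel in
terms of eigenfunctions of an ordinary differential operator. Section \ref{os}
estimates an oscillatory sum built on the eigenvalues. This gives the lower
bound (Section \ref{lo}). The upper bound is proved in Section \ref{up}. The
Appendix states the classical results that we quote.

The corresponding correction term for the zeros of the Airy function was used by
Ivanovici, Lebeau and Planchon \cite{ilp} to count overlapping reflected waves
in a convex domain, and we have borrowed from their work the idea that it
matters after many oscillations. The angular decomposition in Section \ref{up}
is modeled on that of \cite{sss}.

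\section{Preliminaries}\label{pr}

From now on $m\geq2$ and $L$ is $G_m$ or $F_m$. Partial Fourier transform in
$y$ turns $L$ into
\begin{equation}
H(\eta)=-\frac{d^2}{dx^2}+V(x,\eta),
\end{equation}
where $V=x^{2m}|\eta|^2$ for $G_m$ and $V=(\eta_0+\eta_1x+\dots+\eta_mx^m)^2$
for $F_m$. When $V$ has degree $2m$ in $x$, the operator $H(\eta)$ has simple
eigenvalues $\tau_k(\eta)^2$, $k=0,1,\dots$, with real normalized
eigenfunctions $e_k(x,\eta)$. We always write $\ka=k+\frac12$.

The kernel of $F(\sqrt L)\chi(D_y)$ with pole at $(x',0)$ is
\begin{equation}\label{ker}
\frac1{(2\pi)^n}\sum_k\int e^{iy\cdot\eta}F(\tau_k(\eta))\chi(\eta)
e_k(x,\eta)e_k(x',\eta)\,d\eta .
\end{equation}
The norm of this operator on $L^1$ is the supremum over $x'$ of the $L^1$
norm of (\ref{ker}) in $(x,y)$.

Let $g=\sum_{\tau_k\leq K}e_k(x')e_k$. Then $\|g'\|_2\leq K\|g\|_2$, and
therefore $\|g\|_2^4=g(x')^2\leq\|g\|_2\|g'\|_2\leq K\|g\|_2^2$. That is,
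$\sum_{\tau_k\leq K}e_k(x')^2\leq K$. By Plancherel's theorem,
\begin{equation}\label{pl}
\text{the square of the $L^2$ norm of (\ref{ker}) is }O(K^d)
\end{equation}
whenever $F$ and $\chi$ are bounded and supported in balls of radius $O(K)$
about the origin.

Both operators are homogeneous of degree two under dilations $x\mapsto rx$,
$y\mapsto r^{m+1}y$ for $G_m$, and $x\mapsto rx$, $y_j\mapsto r^{j+1}y_j$ for
$F_m$. We shall also use that, for an even Schwartz function $F$,
\begin{equation}\label{hu}
\|F(\sqrt L/\lam)\|_{p\to p}\leq C\|F\|_{*},\qquad\lam>0,\quad 1\leq p\leq\infty,
\end{equation}
where $\|\cdot\|_*$ is a fixed Schwartz seminorm (Appendix II). The letter
$\psi$ denotes real functions in $C_c^\infty(0,\infty)$.

\begin{lemma}\label{red}
{\rm(a)} If $s>s_p(L)$, then for every $\psi$,
$$\|\psi(\sqrt L/K)\cos(t\sqrt L)\|_{p\to p}\leq C(tK)^s,\qquad t,K\geq1.$$
{\rm(b)} Suppose that $\|\psi(\sqrt L/\lam)e^{i\sqrt L}\|_{1\to1}\leq C\lam^s$
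for all $\lam\geq1$ and all $\psi$ supported in $(\frac12,2)$. Then
$s_p(L)\leq2s|\frac1p-\frac12|$.
\end{lemma}

\ni{\bf Proof.} (a) For some $s'\leq s$ the operator
$(1+t^2L)^{-s'/2}\cos(t\sqrt L)$ is bounded on $L^p$ when $t=1$. By dilation
its norm does not depend on $t$. Compose it with
$\psi(\sqrt L/K)(1+t^2L)^{s'/2}$, whose norm is $O((tK)^{s'})$ by (\ref{hu}).

(b) Complex conjugation gives the same bound for $e^{-i\sqrt L}$. Interpolate
with $L^2$, use duality, and sum over dyadic $\lam$, treating the factor
$(1+L)^{-s/2}$ and the low frequencies by (\ref{hu}). $\Box$

\section{Oscillatory sums involving the eigenvalues}\label{os}

\ni{\bf 1. Expansions of the eigenvalues and eigenfunctions.}

Fix $\eta^0$ with $V(x,\eta^0)=x^{2m}$. Define
$$
A(\tau,\eta)=\int(\tau^2-V(x,\eta))_+^{1/2}\,dx,\qquad
\alpha=\frac{\pi}{A(1,\eta^0)},\qquad\xi^0=\alpha\eta^0 .
$$
The function $A$ is homogeneous of degree one, so $A(\alpha,\xi^0)=\pi$. Near
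$(\alpha,\xi^0)$ the set $\{x:V\leq\tau^2\}$ is an interval close to $[-1,1]$
whose ends are simple turning points. Thus $A$ is smooth there and
$A_\tau>0$. Let $\sigma_0(\xi)$ be the solution of $A(\sigma_0,\xi)=\pi$ near
$\alpha$.

Apply Appendix I with $\hbar=1/\ka$. Uniformly for $\xi$ in a small ball $U$
about $\xi^0$, we get
\begin{equation}\label{ev}
\tau_k(\ka\xi)\sim\ka\sigma_0(\xi)+\ka^{-1}\sigma_1(\xi)+\ka^{-3}\sigma_2(\xi)+\dots,
\qquad\sigma_1=-A_2/A_\tau,
\end{equation}
with $A_2$ as in (\ref{a2}). For $|x|\leq\frac12$ we also get
\begin{equation}\label{ef}
e_k(x,\ka\xi)\sim\sum_\pm e^{\pm i\ka S(x,\xi)}\sum_{j\geq0}a_{\pm,j}(x,\xi)\ka^{-j}.
\end{equation}
All the coefficients are smooth, and $S$ is real. The functions $\p_xS$ and
$a_{\pm,0}$ do not vanish. In particular, for large $k$,
\begin{equation}\label{mass}
\int_{-1/2}^{1/2}e_k(x,\ka\xi)^2\,dx\geq c>0 .
\end{equation}

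\begin{lemma}\label{nd}
We have $\det\sigma_0''(\xi^0)\neq0$ and $\sigma_1(\xi^0)\neq0$.
\end{lemma}

\ni{\bf Proof.} 1. For $V=\alpha^2x^{2m}$, scaling gives
$$\int V''(E-V)_+^{-1/2}dx=cE^{(m-1)/2m},\qquad c>0 .$$
Since $m\geq2$, the derivative in $E$ is positive. By (\ref{a2}), $A_2<0$, and
so $\sigma_1(\xi^0)>0$.

2. Differentiate $A(\sigma_0(\xi),\xi)=\pi$ twice. This shows that
$-A_\tau\sigma_0''$ is the restriction of the Hessian $A''$ to the tangent
space of $\{A=\pi\}$. By homogeneity the radial vector lies in the kernel of
$A''$, and it is not tangent. Hence $\sigma_0''$ has the same rank as $A''$. It
is therefore enough to prove that $A''_{\eta\eta}(1,\eta^0)$ is nondegenerate.

For $G_m$ we have $A(1,\eta)=c|\eta|^{-1/m}$. The Hessian of this function has
one positive radial eigenvalue and $n-1$ negative ones.

3. For $F_m$, identify $\eta$ with the polynomial $\sum\eta_jx^j$. The second
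derivative of $(1-P^2)_+^{1/2}$ with respect to $P$ is the distribution
$-(1-P^2)_+^{-3/2}$. Thus $-A''_{\eta\eta}(1,\eta^0)$ is the quadratic form
$$
Q(q)={\rm f.p.}\int_{-1}^1q(x)^2(1-x^{2m})^{-3/2}dx
$$
on polynomials of degree at most $m$, where the finite part is defined by
analytic continuation in the exponent.

Even and odd polynomials are orthogonal for $Q$. In each of these two
subspaces, $Q$ is positive definite on the hyperplane $q(1)=0$, because there
the integral converges. On the other hand,
$$
Q(x^j)=\frac{\Gamma(-\frac12)\,\Gamma(\frac{2j+1}{2m})}{m\,\Gamma(\frac{2j+1}{2m}-\frac12)}<0
\qquad\text{for }j=m-1,\ m .
$$
So each subspace also contains a negative vector. A form that is positive
definite on a hyperplane and has a negative vector is nondegenerate. $\Box$

\medskip
We shrink $U$ so that $|\sigma_1|\geq c>0$ on $U$, and so that $\sigma_0''$
differs there from $\sigma_0''(\xi^0)$ by at most a quarter of the least singular
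value of that matrix.

\bigskip
\ni{\bf 2. The oscillatory sum.}

\begin{lemma}\label{sum}
Let $K$ be large and $K^2\leq t\leq2K^2$. Let
$$\Phi(\xi)=\sigma_0(\xi)+v\cdot\xi+K^{-2}R(\xi),$$
where $v\in\R^n$ and $R$ is real and lies in a bounded subset of $C^\infty(U)$.
Suppose that $a(\xi,\ka)$ is supported in $U'\times[K/2,2K]$, for a fixed
compact set $U'\subset U$, and that
$|\p_\xi^\beta(K\p_\ka)^ja|\leq C_{\beta j}$. Then, uniformly in $v$,
\begin{equation}\label{osc}
\Big|\sum_k\int e^{it(\ka\Phi(\xi)+\ka^{-1}\sigma_1(\xi))}a(\xi,\ka)\,d\xi\Big|
\leq CK^{(1-3n)/2}.
\end{equation}
\end{lemma}

\ni{\bf Proof.} The phase is $\ka t(\Phi+\ka^{-2}\sigma_1)$, and $\ka t$ is of
order $K^3$. Fix a small $c_1>0$. If $|\nabla\Phi|\geq c_1$ on $U'$,
integration by parts gives $O(K^{-\infty})$.

Otherwise, by the inverse function theorem, $\Phi$ has exactly one critical
point $\xi_c$ in $U$. It is nondegenerate, lies in a fixed compact subset of
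$U$, and {\em does not depend on $k$}. The critical point of
$\Phi+\ka^{-2}\sigma_1$ is $\xi_c+O(K^{-2})$, and the critical value is
$\Phi(\xi_c)+\ka^{-2}\sigma_1(\xi_c)+O(K^{-4})$. By stationary phase the
integral equals
$$
c\,(\ka t)^{-n/2}\big[e^{ig(\ka)}a(\xi_c,\ka)+O(K^{-1})\big],\qquad
g(\ka)=t\ka\Phi(\xi_c)+\frac{t\sigma_1(\xi_c)}{\ka},
$$
where $c$ is bounded and independent of $k$.

The error terms add up to $O(K^{-3n/2})$. Now $g''=2t\sigma_1(\xi_c)\ka^{-3}$
is exactly of order $K^{-1}$. By van der Corput's test (\ref{vdc}), the sum of
$e^{ig(\ka)}$ over any subinterval of $[K/2,2K]$ is $O(K^{1/2})$. Summation by
parts gives (\ref{osc}). $\Box$

\section{A lower bound for $F_m$ and $G_m$}\label{lo}

\begin{theorem}\label{th1}
Let $m\geq2$ and let $L$ be $F_m$ or $G_m$. Then
$$s_p(L)\geq\Big(d-\frac23\Big)\Big|\frac1p-\frac12\Big|,\qquad1\leq p\leq\infty.$$
\end{theorem}

\ni{\bf Proof.} By duality we may assume $1\leq p<2$. Put
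$\rho=\frac1p-\frac12$.

1. Take real cutoffs $\psi$ and $\chi$, supported close to $\alpha$ and $\xi^0$
and equal to $1$ at these points. For large $K$ and $|x'|\leq\frac12$, let $f$
be the kernel of $\psi(\sqrt L/K)\chi(D_y/K)$ with pole at $(x',0)$. By
(\ref{hu}) and (\ref{pl}), $\|f\|_1\leq C$ and $\|f\|_2^2\leq CK^d$. Hence
\begin{equation}\label{fp}
\|f\|_p\leq CK^{d(1-1/p)} .
\end{equation}
Let $u(t)=\cos(t\sqrt L)f$. By (\ref{ker}),
\begin{equation}\label{u}
u=\frac1{(2\pi)^n}\sum_k\int e^{iy\cdot\eta}\cos(t\tau_k)\,
\psi\Big(\frac{\tau_k}K\Big)\chi\Big(\frac\eta K\Big)e_k(x,\eta)e_k(x',\eta)\,d\eta .
\end{equation}
Apply (\ref{bs}) with $\hbar=1/K$. It shows that on the support of the
integrand $\ka/K$ is close to $1$, that $\eta/\ka$ lies in a fixed compact
subset of $U$, and that $\tau_{k+1}-\tau_k$ is bounded above and below by
positive constants.

2. Let $Z=\{(x,y):|x|\leq\frac12\}$. We claim that $t\in[K^2,2K^2]$ and $x'$
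can be chosen so that
\begin{equation}\label{l2}
\int_Z|u(t)|^2\,dx\,dy\geq cK^d .
\end{equation}
Take $\phi\in C_c^\infty(1,2)$, nonnegative and of integral one. Since the
$\tau_k$ are separated,
$$
K^{-2}\int\phi(t/K^2)\cos(t\tau_k)\cos(t\tau_l)\,dt=\tfrac12\delta_{kl}+O(K^{-\infty}).
$$
Average the left side of (\ref{l2}) in $t$ with this weight, and in $x'$ over
$[-\frac12,\frac12]$. By Plancherel's theorem in $y$ the result is
$$
\frac1{2(2\pi)^n}\sum_k\int\psi\Big(\frac{\tau_k}K\Big)^2\chi\Big(\frac\eta K\Big)^2
\Big(\int_{-1/2}^{1/2}e_k^2\,dx\Big)^2d\eta+O(K^{-\infty}).
$$
By (\ref{mass}) this is at least $cK^{n+1}$, which proves the claim.

3. Next we show that
\begin{equation}\label{sup}
|u(t,x,y)|\leq CK^{(1-n)/2}\qquad\text{on }Z .
\end{equation}
In (\ref{u}) put $\eta=\ka\xi$ and split the cosine into two exponentials.
Insert the expansions (\ref{ev}) and (\ref{ef}), truncated so far out that the
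remainders contribute $O(K^{-n})$. We obtain $K^n$ times eight sums. Each of
them, or its complex conjugate, has the form (\ref{osc}) with
$$
\Phi=\sigma_0(\xi)+t^{-1}\big(\pm y\cdot\xi\pm S(x,\xi)\pm S(x',\xi)\big).
$$
The factor $\exp(it(\ka^{-3}\sigma_2+\dots))$ belongs to the amplitude, because
$t\ka^{-3}=O(K^{-1})$. Lemma \ref{sum} now gives (\ref{sup}).

4. From (\ref{l2}) and (\ref{sup}) we have
$cK^d\leq\|u(t)\|_p^p\,(CK^{(1-n)/2})^{2-p}$, that is,
$\|u(t)\|_p\geq cK^{d/p+(n-1)\rho}$. Dividing by (\ref{fp}),
$$
\frac{\|u(t)\|_p}{\|f\|_p}\geq cK^{2d\rho+(n-1)\rho}=cK^{(3n+1)\rho}.
$$
Let $s>s_p(L)$. Apply Lemma \ref{red}(a) with a cutoff equal to $1$ on the
support of $\psi$. It bounds the same quotient by $C(tK)^s\leq C'K^{3s}$.
Letting $K\to\infty$ we get $s\geq(n+\frac13)\rho=(d-\frac23)\rho$. $\Box$

\medskip
{\bf Remarks 1.} If $m=1$, then $\sigma_1=0$ and the function $g$ in Lemma
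\ref{sum} is linear. The argument then breaks down, in agreement with
\cite{mst}.

{\bf 2.} The proof applies also to the Martinet operator
$-\p_x^2-(\p_{y_0}+x^2\p_{y_2})^2$ on $\R^3$, a quotient of $F_2$. One only has
to restrict the form $Q$ to even polynomials.

\section{An upper bound for $G_m$}\label{up}

In this section $G=G_m$. Scaling reduces $H(\eta)$ to a single equation. There
are positive numbers $u_k$ and normalized functions $w_k$, of the parity of $k$,
such that $w_k''=u_k^2(z^{2m}-1)w_k$ and
\begin{equation}\label{sc}
|\eta|=u_kb^{-m-1},\qquad\tau_k(\eta)=u_k/b,\qquad e_k(x,\eta)=b^{-1/2}w_k(x/b).
\end{equation}
The first relation defines $b$, which is the turning point.

We have $\|w_k'\|_2\leq u_k$, and $w_k''/w_k\geq u_k^2$ for $|z|\geq\frac32$.
With the differential equation this gives
\begin{equation}\label{dec}
|w_k^{(j)}(z)|\leq C_ju_k^{j+1/2}e^{-cu_k(|z|-3/2)_+}.
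\end{equation}
By (\ref{bs}) with $\hbar=1/u_k$,
\begin{equation}\label{uk}
u_k\sim\alpha\ka+c_1\ka^{-1}+c_2\ka^{-3}+\dots .
\end{equation}

Let $\chi_0$ be a radial cutoff, equal to $1$ for $|\eta|\leq1$ and supported in
$|\eta|<2$. Put $\chi(\eta)=\chi_0(\eta)-\chi_0(2\eta)$, and let $\psi$ be
supported in $(\frac12,2)$. A term is called {\em negligible} if it is
$O(\lam^{-N})$ for every $N$.

\begin{lemma}\label{hi}
Let $M\geq1$, $K\geq c>0$ and $\lam=KM\geq1$. For every $\ep>0$,
$$\|\chi(D_y/K)\psi(\sqrt G/K)e^{iM\sqrt G}\|_{1\to1}\leq C_\ep\lam^{n/2+1/6+\ep}.$$
\end{lemma}

\ni{\bf Proof.} Fix $x'$ and let ${\cal K}(x,y)$ be the kernel (\ref{ker}) of
this operator. On the support of the integrand $b$ is of order $1$ and $u_k$ is
of order $K$. We shall find a set $E$ outside of which ${\cal K}$ has negligible
$L^1$ norm. Then (\ref{pl}) gives, up to a negligible term,
\begin{equation}\label{cs}
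\|{\cal K}\|_1^2\leq CK^{n+1}|E| .
\end{equation}
Throughout, exponents written $C\ep$ have $C$ depending only on $n$.

1. By (\ref{sc}) and (\ref{dec}), each $\eta$-derivative of
$e^{iM\tau_k}e_k(x,\eta)e_k(x',\eta)$ or of the cutoffs costs at most a factor
$CM$. Integration by parts yields
$$
|{\cal K}|\leq C_NK^{n+2}(1+|x|)^{-N}(1+|y|/M)^{-N}.
$$
We may thus restrict to $|x|\leq\lam^\ep$ and $|y|\leq\lam^\ep M$. Taking this
box for $E$, we get $\|{\cal K}\|_1^2\leq C\lam^{n+C\ep}K$. This proves the
lemma when $K\leq\lam^{1/3}$.

2. Assume from now on that $K\geq\lam^{1/3}$, that is, $M\leq K^2$. Terms that
are $O(K^{-\infty})$ are then negligible. By (\ref{dec}) we may assume that $x$
and $x'$ are bounded. We put the set $|y|\leq1/K$ into $E$ and suppose
$|y|>1/K$.

Introduce spherical coordinates in $\eta$. The angular integral is
$$
\int_{S^{n-1}}e^{iy\cdot\eta}d\omega=(2\pi)^{n/2}r^{1-n/2}J_{n/2-1}(r)
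=\sum_\pm e^{\pm ir}j_\pm(r),\qquad r=|y||\eta|,
$$
where $j_\pm$ are symbols for $r\geq c$.

For $-\frac12\leq z\leq2$ we represent $w_k(z)$ by (\ref{airy}), with
$\hbar=1/u_k$. For the remaining negative $z$ we use a partition of unity and
$w_k(-z)=(-1)^kw_k(z)$. Cut the Airy functions smoothly near the value $-1$ of
their argument, and use (\ref{aas}) on the oscillating side. Then $w_k(z)$
becomes a sum of terms of two kinds:
\begin{itemize}
\item[(i)] terms with a factor $e^{\pm iu_kS(z)}$, where
$S(z)=\int_z^\infty(1-s^{2m})_+^{1/2}ds$, supported in $1-z\geq cK^{-2/3}$;
\item[(ii)] terms with no oscillating factor, which are negligible unless
$|z-1|\leq\lam^\ep K^{-2/3}$.
\end{itemize}
Take $b$ as the radial variable of integration. Up to negligible terms,
${\cal K}$ is a finite sum of expressions
\begin{equation}\label{term}
\sum_k(\pm1)^k\int e^{iu_k\Theta(b)}a(b,u_k)\,db,\qquad
\Theta=\frac Mb+\frac Y{b^{m+1}}+S_1\Big(\frac xb\Big)+S_2\Big(\frac{x'}b\Big),
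\end{equation}
possibly with $x$ or $x'$ replaced by its negative. Here $Y=\pm|y|$, and each
$S_i$ is $S$, $-S$ or $0$. The amplitudes satisfy
$$|(K^{-2/3}\p_b)^i(K\p_u)^ja|\leq C_{ij}K^{C_0},$$
with $C_0$ independent of $i$ and $j$. The function $S'$ is H\"older continuous
of order $\frac12$, and $|S^{(i)}|\leq C_iK^{2i/3-1}$ for $i\geq2$ on the support
of the terms (i).

3. Define
$$
\ell=\min\big(K^{-2/3},(KM)^{-1/2}\big),\qquad\gamma=\frac1{K\ell},\qquad
\delta=\frac1K+\frac M{K^2} .
$$
Since $M\leq K^2$, we have $\delta\leq2\gamma$. Split the integral in
(\ref{term}) smoothly into $O(1/\ell)$ pieces, supported in intervals of length
$\ell$. Consider one piece and let $b_0$ be the center of its interval.

The choice of $\ell$ gives $K\ell^i|\p_b^i\Theta|\leq C_i\lam^\ep$ for $i\geq2$
on the support of the amplitude. It also gives
$K\ell|\Theta_b(b)-\Theta_b(b_0)|\leq C\lam^\ep$ on the whole interval.
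Integrating by parts in $b$, we see that the piece is negligible unless
\begin{equation}\label{c1}
|\Theta_b(b_0)|\leq C\lam^{2\ep}\gamma .
\end{equation}
If (\ref{c1}) holds, then $|\Theta(b)-\Theta(b_0)|\leq C\lam^{2\ep}/K$ on the
interval.

Now fix $b$ and sum in $k$. Replace $u_k$ by a long truncation
$\alpha\ka+r(\ka)$ of (\ref{uk}), and absorb $e^{ir(\ka)\Theta}$ into the
amplitude. Since $|\Theta|\leq C\lam^\ep M$ and $r$ is a symbol of order $-1$,
each $\ka$-derivative of the new amplitude costs at most $C\lam^\ep\delta$. By
Poisson's summation formula the sum is negligible if the distance from
$\alpha\Theta(b)$ to $\pi{\mathbb Z}$ exceeds $\lam^{2\ep}\delta$. So the piece
is negligible unless, in addition to (\ref{c1}),
\begin{equation}\label{c2}
{\rm dist}(\alpha\Theta(b_0),\pi{\mathbb Z})\leq C\lam^{2\ep}\delta .
\end{equation}

4. We measure the set of pairs $(x,Y)$ at which this piece is not negligible.
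Suppose first that $S_1=\pm S$. The quantity
$$
(m+1)\Theta+b\Theta_b=\frac{mM}b\pm\Sigma\Big(\frac xb\Big)+\text{a term depending
only on }x'/b,
$$
where $\Sigma(z)=(m+1)S(z)-zS'(z)$, does not contain $Y$. By (\ref{c1}) and
(\ref{c2}), its value at $b_0$ lies within $C\lam^{2\ep}\gamma$ of a fixed
arithmetic progression. The function $\Sigma$ is bounded, and
$$\Sigma'(z)=-m(1-z^{2m})^{-1/2}\leq-m\qquad\text{for }|z|<1.$$
The points with $x/b_0\geq1$ that meet the support lie within $C\ell$ of $b_0$.
Therefore $x$ is confined to a set of measure at most
$C\lam^{2\ep}\min(1,\gamma)$. If $S_1=0$, the same bound follows from (ii),
because $\gamma\geq K^{-1/3}$.

For fixed $x$, both $\Theta$ and $\Theta_b$ are affine in $Y$, with slopes of
order one. Condition (\ref{c1}) puts $Y$ in an interval of length
$C\lam^{2\ep}\gamma$. Condition (\ref{c2}) then leaves a subset of measure at
most $C\lam^{4\ep}\delta(1+\gamma)$. The set of pairs $(x,Y)$ thus has measure
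at most $C\lam^{6\ep}\delta\gamma$.

5. There are $O(1/\ell)$ pieces, and $\gamma/\ell=\max(M,K^{1/3})$. Returning
from $Y$ to $y$, we find
$$
|E|\leq CK^{-n}+C\lam^{C\ep}M^{n-1}\delta\max(M,K^{1/3}).
$$
By (\ref{cs}),
$$
\|{\cal K}\|_1^2\leq CK+C\lam^{n+C\ep}\Big(1+\frac MK\Big)\max\Big(1,\frac{K^{1/3}}M\Big).
$$
If $M\leq K^{1/3}$, the product of the last two factors is at most
$2K^{1/3}\leq2\lam^{1/3}$. Otherwise it is $1+\lam/K^2\leq2\lam^{1/3}$. As
$K\leq\lam$ and $\ep$ is arbitrary, the lemma is proved. $\Box$

\medskip
The remaining frequencies are covered by the elliptic theory.

\begin{lemma}\label{low}
For $\lam\geq1$,
$$\|\chi_0(D_y/\lam)\psi(\sqrt G/\lam)e^{i\sqrt G}\|_{1\to1}\leq C\lam^{n/2}.$$
\end{lemma}

\ni{\bf Proof.} 1. Let $F(\tau)=\psi(|\tau|/\lam)e^{i|\tau|}$. Its Fourier
transform decays rapidly away from $\pm1$, at the scale $1/\lam$. So
$F=F^1+F^2$ with both terms even, where $\widehat{F^1}$ is supported in $[-2,2]$
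and all Schwartz seminorms of $F^2$ are negligible. By (\ref{hu}) we may discard
$F^2(\sqrt G)$.

By finite speed of propagation, the kernel of $F^1(\sqrt G)$ with pole at
$(x',0)$ is supported in $|x-x'|\leq2$, $|y|\leq2(|x'|+2)^m$. It depends only
on the coefficient of $G$ near that set.

2. Let $|x'|\geq3$. Translate $x$ by $x'$ and divide $y$ by $|x'|^m$. Near the
support, $G$ then agrees with an elliptic operator on a fixed large torus, which
belongs to a compact smooth family parametrized by $1/x'$. For such an operator
the contribution of $F^2$ is again negligible, and (\ref{ssse}) bounds the $L^1$
norm of the kernel by $C\lam^{n/2}$. Convolution with the kernel of
$\chi_0(D_y/\lam)$ preserves this bound.

3. Let $|x'|\leq3$. Replace $G$ by $G'=-\p_x^2-W(x)\Delta_y$ on a large torus,
where $W\geq0$ is smooth and equals $x^{2m}$ for $|x|\leq6$. The kernel of
$\chi_0(D_y/\lam)$ decays rapidly at the scale $1/\lam$, so this changes the
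$L^1$ norm negligibly.

The operator $B=G'+|D_y|^2$ is elliptic and commutes with $D_y$. Every power of
$B$ times $\chi_0(D_y/\lam)F^2(\sqrt{G'})$ has negligible norm on $L^2$. Hence
we may again replace $F^1$ by $F$.

Take a smooth $\beta$ with $0\leq\beta\leq1$, vanishing on $[0,0.98]$ and equal
to $1$ near $1$. Set
$$
P^2=G'+\tfrac1{32}|D_y|^2\beta(|D_y|^2B^{-1}),\qquad P\geq0,
$$
with $P=0$ on constants. Then $P$ is a function of $(\sqrt B,D_y)$ which is
homogeneous of degree one. It is smooth and positive on the cone containing the
joint spectrum, away from the vertex. By Appendix II, $P$ is an elliptic
pseudodifferential operator of order one.

Suppose that $|\eta|\leq2\lam$ and that $P$ or $\sqrt{G'}$ is at least
$\lam/2$. Then $G'\geq\lam^2/8$, so $|\eta|^2/B\leq32/33$ and $P=\sqrt{G'}$.
Consequently $\chi_0(D_y/\lam)F(\sqrt{G'})=\chi_0(D_y/\lam)F(P)$, and
(\ref{ssse}) applies. $\Box$

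\begin{theorem}\label{th2}
For all $m\geq2$, $n\geq1$ and $1\leq p\leq\infty$,
$$s_p(G_m)=\Big(d-\frac23\Big)\Big|\frac1p-\frac12\Big| .$$
\end{theorem}

\ni{\bf Proof.} Decompose $\psi(\sqrt G/\lam)e^{i\sqrt G}$ by means of
$$1=\chi_0(\eta/\lam)+\sum_{j\geq1}\chi(2^{-j}\eta/\lam).$$
Lemma \ref{low} handles the first term. In the $j$th term put $M=2^{j/m}$ and
$K=\lam/M$. The dilation by $M$ turns this term into the operator of Lemma
\ref{hi}.

Since $\tau_k(\eta)\geq c|\eta|^{1/(m+1)}$, that operator is zero unless
$K\geq c>0$. So only $O(\log2\lam)$ terms occur, and
$$\|\psi(\sqrt G/\lam)e^{i\sqrt G}\|_{1\to1}\leq C_\ep\lam^{n/2+1/6+\ep}.$$
Lemma \ref{red}(b) gives $s_p(G_m)\leq(n+\frac13)|\frac1p-\frac12|$. Theorem
\ref{th1} is the opposite inequality. $\Box$

\medskip
{\bf Remarks 1.} For $n=1$, Dall'Ara and Martini \cite{dm} proved that $G_m$
satisfies the Mihlin--H\"ormander multiplier theorem with the Euclidean
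smoothness threshold $d/2$. By Theorem \ref{th2}, a sub-Laplacian can therefore
have the Euclidean threshold for spectral multipliers without having it for the
wave equation.

{\bf 2.} We do not decide whether $(1+G_m)^{-s/2}\cos\sqrt{G_m}$ is bounded at
$s=s_p(G_m)$. Nor do we prove an upper bound for $F_m$. There the potential also
has double wells, which the argument of this section does not cover.

\section{Appendix}

{\bf I. Airy functions and eigenfunctions}

The function $Ai(r)$ decays rapidly with all its derivatives as $r\to+\infty$.
For $r\geq1$,
\begin{equation}\label{aas}
Ai(-r)=\sum_\pm e^{\pm\frac23ir^{3/2}}b_\pm(r),
\end{equation}
where $b_\pm$ are elliptic symbols of order $-\frac14$. The derivative $Ai'$ has
the same form with symbols of order $\frac14$.

Let $V(x,\xi)$ be a real polynomial in $x$ of even degree, with positive leading
coefficient and with coefficients smooth in $\xi$. Suppose that, for
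$(\tau,\xi)$ near a given point, $\{V\leq\tau^2\}$ is an interval $[x_-,x_+]$
close to $[-1,1]$, and that $\p_xV\neq0$ at both ends. The following statements
about $-\hbar^2d^2/dx^2+V$ are classical. They hold uniformly in $\xi$ as
$\hbar\to0$.

The eigenvalues $\tau^2$ in this range are given by the Bohr--Sommerfeld rule
\cite{hr,cdv}
\begin{equation}\label{bs}
A(\tau,\xi)+\hbar^2A_2(\tau,\xi)+\hbar^4A_4(\tau,\xi)+\dots\sim\pi\hbar(k+\tfrac12).
\end{equation}
The coefficients are smooth, $A=\int(\tau^2-V)_+^{1/2}dx$, and
(see also \cite[\S10.7]{bo})
\begin{equation}\label{a2}
A_2=-\frac1{24}\,\frac{d}{dE}\int\frac{\p_x^2V}{(E-V)_+^{1/2}}\,dx\ \Big|_{E=\tau^2}.
\end{equation}

Let $\zeta(x,\tau,\xi)$ be the smooth function with a simple zero at $x_+$ such
that $\frac23(-\zeta)^{3/2}=\int_x^{x_+}(\tau^2-V)^{1/2}$ for $x_-<x<x_+$, and
$\frac23\zeta^{3/2}=\int_{x_+}^x(V-\tau^2)^{1/2}$ for $x>x_+$. For
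$-\frac12\leq x\leq2$, the normalized eigenfunction that is positive near
$+\infty$ equals
\begin{equation}\label{airy}
\hbar^{-1/6}\big[a\,Ai(\hbar^{-2/3}\zeta)+\hbar^{4/3}\tilde a\,Ai'(\hbar^{-2/3}\zeta)\big]
+O(\hbar^\infty).
\end{equation}
Here $a$ and $\tilde a$ are asymptotic series in powers of $\hbar$, with
coefficients smooth in $(x,\tau,\xi)$. The leading coefficient of $a$ is
positive.

Up to normalization, (\ref{airy}) is Olver's expansion of the solution that
decays at $+\infty$ \cite[Chap.~11, \S7]{ol}. The normalizing factor has an
expansion of the same type. It is computed by stationary phase from
(\ref{airy}) and its counterpart at $x_-$, using a partition of unity and the
Fourier integral for $Ai$. Formula (\ref{ef}) follows from (\ref{airy}),
(\ref{aas}) and (\ref{ev}).

\medskip
\ni{\bf II. Other quoted results}

Inequality (\ref{hu}) is Hulanicki's theorem \cite{hu} for $F_m$. It passes to
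$G_m$ and to the Martinet operator by transference, since each is the image of
the sub-Laplacian of a Carnot group in a quasi-regular representation.

Van der Corput's test \cite[Theorem 5.9]{ti} states that, if $g$ is real and
$|g''|$ is comparable to $\mu$ on an interval $I$ with $|I|\geq1$, then
\begin{equation}\label{vdc}
\Big|\sum_{k\in I}e^{ig(k)}\Big|\leq C(|I|\mu^{1/2}+\mu^{-1/2}).
\end{equation}

Let $P\geq0$ be a self-adjoint elliptic classical pseudodifferential operator of
order one on a compact manifold of dimension $n+1$. The theorem of Seeger, Sogge
and Stein \cite{sss} gives
\begin{equation}\label{ssse}
\|\psi(P/\lam)e^{iP}\|_{1\to1}\leq C\lam^{n/2},\qquad\lam\geq1,
\end{equation}
uniformly over compact smooth families of such operators.

Finally, let $P_1,\dots,P_N$ be commuting self-adjoint classical
pseudodifferential operators of order one on a compact manifold, with
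$\sum P_j^2$ elliptic. If $h$ is a classical symbol on $\R^N$, then
$h(P_1,\dots,P_N)$ is a classical pseudodifferential operator. Its principal
symbol is obtained by substituting those of the $P_j$ into the leading part of
$h$ \cite{str}.

\begin{thebibliography}{99}\small
\bibitem{bc} J.~Barros-Neto and F.~Cardoso, Bessel integrals and fundamental
solutions for a generalized Tricomi operator, J. Funct. Anal. 183 (2001).
\bibitem{bo} C.~M.~Bender and S.~A.~Orszag, {\em Advanced Mathematical Methods
for Scientists and Engineers}, McGraw-Hill, 1978.
\bibitem{cdv} Y.~Colin de Verdi\`ere, Bohr--Sommerfeld rules to all orders,
Ann. Henri Poincar\'e 6 (2005).
\bibitem{dm} G.~M.~Dall'Ara and A.~Martini, An optimal multiplier theorem for
Grushin operators in the plane, I, Rev. Mat. Iberoam. 39 (2023).
\bibitem{hr} B.~Helffer and D.~Robert, Puits de potentiel g\'en\'eralis\'es et
asymptotique semi-classique, Ann. Inst. H. Poincar\'e Phys. Th\'eor. 41 (1984).
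\bibitem{hu} A.~Hulanicki, A functional calculus for Rockland operators on
nilpotent Lie groups, Studia Math. 78 (1984).
\bibitem{ilp} O.~Ivanovici, G.~Lebeau and F.~Planchon, Strichartz estimates for
the wave equation on a 2D model convex domain, arXiv:2008.03598.
\bibitem{mm} A.~Martini and D.~M\"uller, An FIO-based approach to $L^p$-bounds
for the wave equation on 2-step Carnot groups: the case of M\'etivier groups,
preprint, 2024.
\bibitem{mmn} A.~Martini, D.~M\"uller and S.~Nicolussi Golo, Spectral
multipliers and wave equation for sub-Laplacians: lower regularity bounds of
Euclidean type, J. Eur. Math. Soc. 25 (2023).
\bibitem{me} R.~Meyer, {\em $L^p$-estimates for the wave equation associated to
the Gru\v sin operator}, thesis, Kiel, 2006.
\bibitem{mi} A.~Miyachi, On some estimates for the wave equation in $L^p$ and
$H^p$, J. Fac. Sci. Univ. Tokyo 27 (1980).
\bibitem{mse} D.~M\"uller and A.~Seeger, Sharp $L^p$ bounds for the wave
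equation on groups of Heisenberg type, Anal. PDE 8 (2015).
\bibitem{mst} D.~M\"uller and E.~M.~Stein, $L^p$-estimates for the wave equation
on the Heisenberg group, Rev. Mat. Iberoam. 15 (1999).
\bibitem{ol} F.~W.~J.~Olver, {\em Asymptotics and Special Functions}, Academic
Press, 1974.
\bibitem{pe} J.~C.~Peral, $L^p$ estimates for the wave equation, J. Funct. Anal.
36 (1980).
\bibitem{sss} A.~Seeger, C.~D.~Sogge and E.~M.~Stein, Regularity properties of
Fourier integral operators, Ann. of Math. 134 (1991).
\bibitem{str} R.~S.~Strichartz, A functional calculus for elliptic
pseudo-differential operators, Amer. J. Math. 94 (1972).
\bibitem{ti} E.~C.~Titchmarsh, {\em The Theory of the Riemann Zeta-Function},
2nd ed., Oxford, 1986.
\end{thebibliography}
\end{document}
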